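\documentclass[10pt]{amsart}
\usepackage{amsfonts,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmC}{Theorem C}

\def\qq{\mathbb{Q}}
\def\pp{\mathbb{P}}
\def\rr{\mathbb{R}}
\def\zz{\mathbb{Z}}
\def\cc{\mathbb{C}}
\def\oo{\mathcal{O}}
\def\uu{\mathcal{U}}
\def\ord{\operatorname{ord}}
\def\ov{\overline}
\numberwithin{equation}{section}

\begin{document}

\title{Galois orbits of higher order Weierstrass points}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract} Let $X$ be a curve of genus $g\geq 2$ over a number field. We show that almost all of the $gn^2$ Weierstrass points of order $n$ on $X$ have degree at least a fixed power of $n$. If the jacobian of $X$ fails to have potentially good reduction at some place, the exponent can be taken larger than one, and in genus two it can be any number below $4/3$. This is a partial analogue in higher genus of Serre's theorem on the torsion points of an elliptic curve. The proof combines potential theory on Berkovich curves with a variance estimate for Galois orbits, which we obtain by Vojta's method.
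\end{abstract}

\maketitle

\section{Introduction}

Consider a geometrically connected smooth projective curve $X$ of genus $g\geq 2$ over a number field $K$, with jacobian $J$. Fix a divisor class $\xi$ of degree one on $X$, defined over $K$. For $n\geq g$ let $X_n$ be the Weierstrass divisor of the class $(n+g-1)\xi$. It has degree $gn^2$, and its support consists of the points $q$ for which $(n+g-1)\xi-nq$ is effective. We call these the Weierstrass points of order $n$. Up to a finite extension of $K$, this covers the high powers of any ample line bundle, for instance the canonical one.

On an elliptic curve the same definition gives the $n$-torsion points. De Jong \cite{dj} pursued this analogy: for Galois covers of the projective line he recovered local canonical heights as limits of logarithmic averages over $X_n$. That theorem, like the equidistribution theorems of Mumford-Neeman \cite{ne} and Amini \cite{am}, concerns $X_n$ as a whole. The arithmetic of torsion points, on the other hand, depends on knowing that their individual Galois orbits are large, as in Serre's theorem \cite{se}. Here we prove that on any fixed curve of higher genus, almost all Weierstrass points have large Galois orbits.

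Throughout we put:
\[ \kappa=1 \quad\textrm{if } g=2\, , \qquad \kappa=\frac{1}{g(g+2)} \quad\textrm{if } g\geq 3\, . \]

\begin{thmA} Let $0<\epsilon<\kappa$. Then all but $O(n^{2-\epsilon/4})$ of the points $q$ of $X_n$ satisfy:
\[ [K(q)\colon K]\geq n^{\kappa/2-\epsilon}\, . \]
\end{thmA}

Our main result says that a single degenerate place forces the degrees to grow faster than linearly.

\begin{thmB} Suppose that there is a place of $K$ at which $J$ does not have potentially good reduction. Let $0<\epsilon<\kappa$. Then all but $O(n^{2-\epsilon/4})$ of the points $q$ of $X_n$ satisfy:
\[ [K(q)\colon K]\geq n^{1+\kappa/3-\epsilon}\, . \]
\end{thmB}

Both theorems hold for all orders $n$, with no condition on the factorization of $n$ or on the endomorphisms of $J$. As an example, take a curve $y^2=F(x)$ with $F$ of degree five, let $\xi$ be the point at infinity, and suppose that the stable reduction at some prime has a non-separating node. Cantor's division polynomial $\psi_n$ \cite{ca} has degree about $n^2$. By Theorem B its irreducible factors of degree less than $n^{4/3-\epsilon}$ have total degree $o(n^2)$.

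Arithmetic properties of higher order Weierstrass points were studied by Silverman \cite{si} and Burnol \cite{bu}. Their average height is bounded, so by Northcott's theorem their typical degree tends to infinity. We know of no earlier lower bound by a power of $n$ that is valid for all curves. We do not reach a full analogue of Serre's theorem, which would say that $X_n$ is irreducible apart from a part of bounded degree. Our exponents are smaller than $2$, and we prove nothing about the exceptional points.

The use of a degenerate place goes back to Serre's argument with the Tate curve \cite{se0}. In our situation this local argument gives ramification of index $O(n)$, for a positive proportion of the points. To go beyond that we need a global input. Let $v$ be a place of $K$, let $X_v$ be the analytic space of $X$ over $K_v$, and let $\mu_v$ be the Arakelov-Zhang probability measure on $X_v$. For a function $f$ on $X_v$ and $q\in X(\ov K)$ we write:
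\[ \langle f\rangle_q=\frac{1}{[K(q)\colon K]}\sum_{\sigma\colon K(q)\to\ov K_v} f(\sigma q)\, , \]
where $\sigma$ runs over the $K$-embeddings. Fix a nef adelic line bundle $\ov A$ on $X$ with $\deg A>0$ and $\ov A^2=0$. By a \emph{test function} we mean a continuous function $f\colon X_v\to\rr$ such that the twists $\ov A(f)$ and $\ov A(-f)$ are semipositive, and such that $f$ is $1$-Lipschitz on classical points for the chordal distance in a fixed projective embedding. Let $h(q)$ be the N\'eron-Tate height of $q-\xi$. Our conventions are given in Section \ref{heights}.

\begin{thmC} There is a constant $C$ such that for all $n\geq g$, all $R\geq\log n$, all $0<\beta\leq 1$ and all test functions $f$ with $|f|\leq\beta$, we have:
\[ \sum_{\substack{q\in X_n\\ h(q)\leq R}}\Big(\langle f\rangle_q-\int_{X_v} f\,\mu_v\Big)^2\leq C\beta R\, n^{2-\kappa}\log n\, . \]
\end{thmC}

By the Bogomolov conjecture, which is a theorem, Weierstrass points cannot form a generic sequence of height tending to zero on $X$. They do lift to points of height zero on the product of $X$ with a theta divisor, for a line bundle depending on $n$. This is a bundle of the kind introduced by Vojta \cite{vo}. We apply the variational principle of Szpiro-Ullmo-Zhang \cite{suz} and Yuan \cite{yu} to it. The genericity that this principle requires is replaced by a Dyson lemma, proved by the method of Faltings's product theorem \cite{fa}, \cite{na}. The closest work on similar intersections that we know of is that of Amoroso-Masser-Zannier \cite{amz}, who bound heights in a toric setting, and that of Barroero-Dill-K\"uhne \cite{bdk}, who use a Vojta inequality to study a curve meeting the multiples of another curve.

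The paper is organized as follows. Section \ref{heights} collects what we need on heights and measures. In Section \ref{sub} we show that few Weierstrass points are mapped into any proper subvariety of small degree of the theta divisor. From this we deduce the Dyson lemma in Section \ref{dyson}, and then Theorem C in Section \ref{proofC}. Section \ref{annulus} contains the local analysis at a degenerate place. Theorems A and B follow in Section \ref{proofAB}.

\section{Heights and canonical measures} \label{heights}

Implied constants, and constants called $c$ or $C$, may depend on $X$, $\xi$, $\epsilon$ and on auxiliary data such as $v$ and $\ov A$. They never depend on $n$, on the test function, or on the parameters $R,\beta,\delta,\tau,k$. We may and do assume that $n$ is large. Multiplicities in $X_n$ are bounded (Lemma \ref{discs}), so it is immaterial whether points are counted with multiplicity.

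We use adelic line bundles as in \cite{zh2}, \cite{yz}, and write them additively. Let $d_w$ be the local factors in the product formula for $K$, and let $\cc_w$ be the completion of $\ov K_w$. The height of a point $q$ with respect to $\ov M$ is:
\[ h_{\ov M}(q)=-\sum_w d_w\,\langle\log\|s\|_w\rangle_q\, , \]
where $s$ is any non-zero element of the fiber of $M$ over $K(q)$. For a function $f$ at the place $v$, the twist $\ov M(f)$ is obtained by multiplying the norm at $v$ by $e^{-f/d_v}$. It has height $h_{\ov M}(q)+\langle f\rangle_q$. We call $\ov M$ nef if its metrics are semipositive and its height is non-negative. All nef bundles below are sums of pull-backs of nef adelic bundles with ample underlying line bundle. On a curve, a continuous metric on an ample bundle is semipositive when its curvature measure is non-negative (cf.\ \cite{th}).

We need the following form of the arithmetic Siu inequality (\cite{yu}, Theorem 2.2 and \cite{yz}, Theorem 5.2.2).

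\begin{thm}[Yuan] \label{siu}
Let $\ov M_1,\ov M_2$ be nef adelic $\qq$-line bundles on a smooth projective variety of dimension $g$ over $K$. If $\ov M_1^{g+1}>(g+1)\ov M_1^g\cdot\ov M_2$, then a positive multiple of $\ov M_1-\ov M_2$ has a non-zero section whose supremum norm is at most $1$ at every place.
\end{thm}

Let $\iota\colon X\to J$ be the embedding $q\mapsto q-\xi$. Let $W$ be the $(g-1)$-st symmetric power of $X$, and define $\psi\colon W\to J$ by $\psi(E)=(g-1)\xi-E$. Then $W$ is smooth, and $\psi$ is birational onto a theta divisor $\Theta$. We have (cf.\ \cite{ne}):
\[ X_n=\iota^*[n]^*\Theta\, . \]
If $\ov M$ is a line bundle on $J$ numerically equivalent to $m\Theta$, with its canonical metrics, then by \cite{zh}, Section 4.7 and \cite{he}, Section 4:
\begin{equation} \label{curvature}
c_1(\iota^*\ov M)_v=mg\,\mu_v\, .
\end{equation}
Let $L=\oo_J(\Theta+[-1]^*\Theta)$. This bundle is symmetric, ample and globally generated. With its canonical metrics it is nef, and $\ov L^{g+1}=0$. We put $\ov H=\iota^*\ov L$ and $h=h_{\ov H}$.

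\begin{lem} \label{meanheight}
For $R>0$, the number of $q\in X_n$ with $h(q)>R$ is $O(n^2/R)$.
\end{lem}
\begin{proof}
Give $\oo_J(\Theta)$ canonical metrics, and let $\ov M_n$ be its pull-back under $[n]\circ\iota$. The norm of the canonical section of $\oo_J(\Theta)$ is bounded at each place, and is at most $1$ at almost all places. Since $\ov H$ is semipositive, computing $\ov H\cdot\ov M_n$ with the pull-back of this section gives:
\[ \sum_{q\in X_n}h(q)\leq\ov H\cdot\ov M_n+O(1)=O(n^2)\, . \]
The lemma follows because $h\geq 0$.
\end{proof}

Now put $Y=X\times W$ and consider:
\[ \pi\colon Y\to J\, ,\quad \pi(q,y)=n\,\iota(q)-\psi(y)\, ,\qquad \ov V=\pi^*\ov L\, . \]
The variety $Y$ has dimension $g$, the bundle $\ov V$ is nef, and $\ov V^{g+1}=0$. We use the same symbol for a bundle on $X$ or $W$ and for its pull-back to $Y$.

\begin{prop} \label{push}
Let $f$ be a test function plus a constant. Then:
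\[ \ov V^g\cdot\ov\oo(f)=gn^2\,(L^g)\int_{X_v}f\,\mu_v\, . \]
\end{prop}
\begin{proof}
Let $\ov M$ be the pull-back of $\ov L$ to $J\times W$ under $(z,y)\mapsto z-\psi(y)$. Let $\ov D$ be the Deligne pairing of $g$ copies of $\ov M$ along the projection to $J$ (\cite{yz}, Section 4.1). By base change and the projection formula, the left hand side equals $\int f\,c_1(\iota^*[n]^*\ov D)_v$.

By the theorem of the cube, $\ov M$ is a sum of three adelic bundles on which $([2]\times 1)^*$ acts as multiplication by $1$, $2$ and $4$. The first of these comes from $W$. By multilinearity $\ov D=\sum_{i=0}^{2g}\ov D_i$, where $[2]^*\ov D_i=2^i\ov D_i$ and $\ov D_0$ comes from $\operatorname{Spec}K$. For $i\geq 1$ this relation determines the metrics of $\ov D_i$, and for $i\geq 3$ it forces $D_i$ to be torsion. Hence $\ov D$ carries canonical metrics, up to constants.

The class $L^g$ is a zero-cycle, and the inverse image in $J\times W$ of a point of $J$ projects birationally onto a translate of $\Theta$. So $D$ is numerically equivalent to $(L^g)\,\Theta$. We conclude by (\ref{curvature}).
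\end{proof}

\section{Subvarieties of the theta divisor} \label{sub}

In this section we work over $\cc$. We fix a flat K\"ahler metric on $J$ and give $X$ the induced metric.

\begin{lem} \label{discs}
A disc of radius $1/n$ in $X$ contains $O(1)$ points of $X_n$, counted with multiplicity.
\end{lem}
\begin{proof}
Work in one of finitely many coordinate discs, and lift $\iota$ to a map $\tilde\iota$ into $\cc^g$. Let $\theta$ be a theta function with divisor $\Theta$. In the coordinate $t=t_0+z/n$, the divisor $X_n$ is cut out by:
\[ z\mapsto\theta\Big(a+\frac{\tilde\iota(t_0+\eta z)-\tilde\iota(t_0)}{\eta}\Big)\, , \]
where $\eta=1/n$ and $a$ represents $n\,\iota(t_0)$ in a bounded fundamental domain. This is a holomorphic family of functions of $z$, also at $\eta=0$, and the parameters $(a,t_0,\eta)$ stay in a compact set. In such a family, the members that are not identically zero have a uniformly bounded number of zeros in a fixed compact disc (see \cite{fy}).
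\end{proof}

\begin{prop} \label{tube}
Let $1\leq e\leq g-1$ and $D\geq 1$. Let $Z\subset J$ be a closed algebraic subset of pure codimension $e+1$ and of degree at most $D^e$ with respect to $L$. Then the number of $q\in X_n$ with $n\,\iota(q)\in Z$ is $O(Dn^{2-\kappa})$, uniformly in $Z$ and $D$.
\end{prop}
\begin{proof}
If $g=2$ then $Z$ has at most $D$ points. Each fiber of $[n]\circ\iota$ lies in a torsion packet, and the torsion packets on $X$ have bounded size \cite{bp}. So the number in question is $O(D)$.

Let $g\geq 3$ and put $\rho=n^{-\kappa/2}$. We may assume that $D\rho^2\leq 1$, as otherwise the claim is trivial. Let $\mu$ be the normalized area measure of $X$, and let $\nu$ be its image under $[n]\circ\iota$.

We first bound the Fourier coefficients of $\nu$. The pull-back to $X$ of a non-trivial character of $J$ is locally a constant times $\exp(i\lambda\operatorname{Re}\int\omega)$, where $\omega$ is a holomorphic differential of norm one and $\lambda\geq cn$. The zeros of $\omega$ have order at most $2g-2$. So at each point, some partial derivative of $\operatorname{Re}\int\omega$ of order between $1$ and $2g-1$ is non-zero. Van der Corput's lemma (\cite{st}, Chapter VIII, Proposition 5) and the compactness of the unit sphere of differentials now give, for every non-trivial character $\chi$:
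\[ |\hat\nu(\chi)|\leq Cn^{-1/(2g)}=C\rho^{g+2}\, . \]

Let $Z_\rho$ be the $\rho$-neighborhood of $Z$. By Lelong's lower bound for the volume of an analytic set in a ball, a $\rho$-separated subset of $Z$ has $O(D^e\rho^{-2\dim Z})$ elements. Hence:
\[ \operatorname{vol}(Z_{2\rho})\leq CD^e\rho^{2e+2}\leq CD\rho^4\, . \]
Let $\phi$ be a smooth probability density, supported in the ball of radius $\rho$ about the origin, with $\|\phi\|_2\leq C\rho^{-g}$. The convolution of $\phi$ with the indicator function of $Z_{2\rho}$ is non-negative, and equals $1$ on $Z_\rho$. Expanding it in a Fourier series and using Cauchy-Schwarz, we obtain:
\[ \nu(Z_\rho)\leq\operatorname{vol}(Z_{2\rho})+\operatorname{vol}(Z_{2\rho})^{1/2}\,\|\phi\|_2\,\sup_{\chi\neq 1}|\hat\nu(\chi)|\leq CD\rho^4\, . \]

If $n\,\iota(q)\in Z$, then $[n]\circ\iota$ maps the disc of radius $\rho/n$ about $q$ into $Z_\rho$. For $q\in X_n$ these discs have bounded overlap, by Lemma \ref{discs}. Their number is therefore at most $Cn^2\rho^{-2}\nu(Z_\rho)\leq CDn^{2-\kappa}$.
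\end{proof}

\section{A Dyson lemma} \label{dyson}

Fix very ample line bundles $P$ on $X$ and $Q$ on $W$ such that $P-2H$, $Q-2\psi^*L$, $T_X\otimes P$ and $T_W\otimes Q$ are globally generated. Give $P$ and $Q$ adelic metrics. As $\psi^*L$ is big, there is a dense open $K$-subvariety $\Theta^\circ$ of $\Theta$ over which $\psi$ is an isomorphism, and over which $h_{\ov Q}\leq C(1+h_{\ov L}\circ\psi)$.

Let $X_n^\circ$ be the set of $q\in X_n$ with $n\,\iota(q)\in\Theta^\circ$. By Proposition \ref{tube} it omits only $O(n^{2-\kappa})$ points of $X_n$. For $q\in X_n^\circ$ there is a unique point $z_q=(q,y_q)$ of $Y$ with $\pi(z_q)=0$. It is defined over $K(q)$, and:
\begin{equation} \label{heightbounds}
h_{\ov P}(q)\leq C(1+h(q))\, ,\qquad h_{\ov Q}(y_q)\leq C(1+n^2h(q))\, .
\end{equation}

Expand a section of a line bundle on $Y$ at a point, using a local coordinate on $X$ and local coordinates on $W$. We say that it \emph{vanishes to order} $(a,b)$ if there is no term of bidegree $(i,j)$ with $i\leq a$ and $j\leq b$. This condition defines an ideal in the local ring, independent of the choices.

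\begin{prop} \label{dysonprop}
Let $0<\tau\leq 1$ and $k\geq 2g/\tau$, and let $F$ be a non-zero section of $kV$. Then the number of $q\in X_n^\circ$ such that $F$ vanishes to order $(\tau kn^2,\tau k)$ at $z_q$ is $O(n^{2-\kappa}/\tau)$.
\end{prop}
\begin{proof}
We work over $\cc$, and may assume that $\tau\geq n^{-\kappa}$. The bundle $N=n^2P+Q$ is very ample, and $(N^g)=O(n^2)$. By the parallelogram law:
\[ V+(n\iota+\psi)^*L=2n^2H+2\psi^*L\, . \]
So $N-V$ has a non-zero section. Multiplying by its $k$-th power, we may assume that $F$ is a section of $kN$.

Put $a=\lfloor\tau kn^2/g\rfloor$ and $b=\lfloor\tau k/g\rfloor$. For $0\leq r\leq g$ let $I_r$ be the ideal sheaf generated by the local partial derivatives of $F$ of order at most $ra$ along $X$ and at most $rb$ along $W$. Let $Z_r$ be its zero set.

There is an integer $C_0$ such that each $I_r\otimes N^{\otimes C_0k}$ is globally generated. Indeed, the tangent sheaves of the punctured affine cones over $(X,P)$ and $(W,Q)$ are generated by finitely many homogeneous derivations of the section rings. Each of these raises the degree by a bounded amount. We apply at most $ra\leq kn^2$ derivations of the first kind and at most $rb\leq k$ of the second kind to $F$, and multiply by forms to equalize the bidegrees.

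Let $q$ be as in the statement, so that $z_q\in Z_g$. Choose a chain of irreducible components of $Z_g\subset\cdots\subset Z_0$ through $z_q$. There are $g+1$ of them, of dimensions between $0$ and $g-1$. So for some $r<g$, the point $z_q$ lies on a common irreducible component of $Z_r$ and $Z_{r+1}$. It suffices to fix $r$ and an integer $1\leq e\leq g$, and to count the $z_q$ on the common components $Z$ of codimension $e$.

Choose $e$ general sections of $I_r\otimes N^{\otimes C_0k}$. Each $Z$ is an irreducible component of their zero scheme, say with multiplicity $m_Z$. By the refined B\'ezout theorem (\cite{fu}, Section 12.3):
\begin{equation} \label{bezout}
\sum_Z m_Z\deg_NZ\leq (C_0k)^e\,(N^g)\leq Ck^en^2\, .
\end{equation}
At a general point of $Z$, choose $e$ of the $g$ coordinate directions that span a complement to the tangent space of $Z$. The zero scheme is a local complete intersection there, so $m_Z$ is the length of its intersection with this coordinate plane. As $Z\subset Z_{r+1}$, all elements of $I_r$ vanish to order $(a,b)$ at the point. There are two cases.

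Suppose that $Z$ is not of the form $X\times Z'$. Then the direction of $X$ is not tangent to $Z$ at a general point, and we can include it among the chosen directions. Counting monomials gives:
\[ m_Z\geq(a+1)\binom{b+e-1}{e-1}\geq c\,n^2(\tau k)^e\, . \]
By (\ref{bezout}) these $Z$ have total degree $O(\tau^{-g})$. Each of them either lies over a single point of $X$, or dominates $X$ and then has degree at least $n^2$. Either way it contains at most $g\deg_NZ$ of the points $z_q$. This accounts for $O(\tau^{-g})$ points. We have $\tau^{-g}\leq n^{2-\kappa}/\tau$, because $\tau\geq n^{-\kappa}$ and $g\kappa\leq 2$.

Suppose that $Z=X\times Z'$. Then $m_Z\geq\binom{b+e}{e}\geq c(\tau k)^e$, and $\deg_NZ\geq n^2\deg_QZ'$. So the $Z'$ have total degree $O(\tau^{-e})$. We need only those that meet $\psi^{-1}(\Theta^\circ)$. Their images in $J$ have codimension $e+1$ and total degree $O(\tau^{-e})$. By Proposition \ref{tube} with $D=C/\tau$, they account for $O(n^{2-\kappa}/\tau)$ points.
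\end{proof}

\section{Proof of Theorem C} \label{proofC}

Let $f$ be a test function with $|f|\leq\beta\leq 1$, and write $\mu_v(f)$ for its integral. Let $0<\delta\leq\beta$, and choose a rational number $\lambda$ with:
\[ \frac{n^2\delta}{7\beta\deg A}\leq\lambda\leq\frac{n^2\delta}{6\beta\deg A}\, . \]
We first construct a section that is small wherever $f$ is well below its mean.

\begin{prop} \label{section}
For some arbitrarily large integers $k$ there is a non-zero section $F$ of $kV$ over $K$ such that $\|F\|_w\leq 1$ for all $w\neq v$, and:
\[ d_v\log\|F\|_v\leq k\lambda\,\big(f-\mu_v(f)+\delta/2\big)\, . \]
\end{prop}
\begin{proof}
The bundles $\ov A_1=\ov A(f+\beta+\delta/2)$ and $\ov A_2=\ov A(\mu_v(f)+\beta)$ are nef. As $\ov A^2=0$, on $X$ we have:
\[ \ov A_1^2\geq 0\, ,\qquad \ov A_1\cdot\ov A_2\leq 5\beta\deg A\, . \]
Put $\ov M_1=\ov V+\lambda\ov A_1$ and $\ov M_2=\lambda\ov A_2$, and let $d=(L^{g-1}\cdot\Theta)=(L^g)/2$. By the projection formula, an intersection number on $Y$ with three factors from $X$ vanishes, and $\ov V^{g-1}\cdot\ov A_i\cdot\ov A_j=d\,(\ov A_i\cdot\ov A_j)$. By Proposition \ref{push} we have $\ov V^g\cdot(\ov A_1-\ov A_2)=gdn^2\delta$. Since $\ov V^{g+1}=0$, we find:
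\[ \ov M_1^{g+1}-(g+1)\ov M_1^g\cdot\ov M_2\geq g(g+1)d\lambda\,\big(n^2\delta-5\lambda\beta\deg A\big)>0\, . \]
Theorem \ref{siu} provides $F$ for one value of $k$, and we can take powers.
\end{proof}

\begin{prop} \label{vanishing}
There are constants $c_1\in(0,1)$ and $C_1$ with the following property. Suppose that $n^2\delta^2/\beta\geq C_1$ and $R\geq\log n$, and put $\tau=c_1\delta^2/(\beta R)$. Let $F$ be as in Proposition \ref{section}. If $q\in X_n^\circ$ satisfies:
\[ h(q)\leq R\, ,\qquad\langle f\rangle_q\leq\mu_v(f)-\delta\, , \]
then $F$ vanishes to order $(\tau kn^2,\tau k)$ at $z_q$.
\end{prop}
\begin{proof}
Fix a rational section $s$ of $L$ that generates $L$ at the origin. The rational function $G=F/\pi^*s^k$ is regular at $z_q$. Suppose that the conclusion fails. Among the bidegrees $(i,j)$ with $i\leq\tau kn^2$ and $j\leq\tau k$ that occur in $G$, choose one that is minimal for the product ordering. By minimality, the corresponding part of $G$ does not depend on the coordinates on the two factors. It is a non-zero element:
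\[ \Phi\in\Omega_{X,q}^{\otimes i}\otimes\operatorname{Sym}^j\Omega_{W,y_q} \]
defined over $K(q)$. Fix adelic norms on $T_X$ and $T_W$, and let $\|\Phi\|_w$ be the supremum of $|\Phi|_w$ on pairs of unit tangent vectors. We bound this at every conjugate of $z_q$ over $\cc_w$.

Let $S$ be a finite set of places containing $v$ and the archimedean places. We take $S$ so large that outside it our varieties have smooth models, $\iota$ and $\psi$ extend, all norms come from the models, and $s$ generates $L$ along the zero section. This set does not depend on $n$.

Let $w\notin S$. The residue class of $z_q$ is a product of open unit balls. It is mapped by $\pi$ into the residue class of the origin, where $\|s\|_w=1$. Hence $|G|_w\leq 1$ on it, and $\|\Phi\|_w\leq 1$.

Let $w\in S$. By the inverse function theorem, applied on a finite cover, there is an $r>0$ with the following property. For every $\cc_w$-point of $X$ or $W$ there is an analytic map from the ball of radius $r$ in its tangent space to the variety, which is tangent to the identity and has bounded Lipschitz constant. We use the ball of radius $r/n^2$ at $q$ and the ball of radius $r$ at $y_q$. On their product:
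\[ \pi(t,y)=n\,\big(\iota(t)-\iota(q)\big)-\big(\psi(y)-\psi(y_q)\big)\, . \]
After shrinking $r$, independently of $n$ and $q$, this stays in a fixed neighborhood of the origin on which $\log\|s\|_w$ is bounded. If $w=v$, then moreover $\lambda f$ varies by $O(1)$ on the product, since $f$ is Lipschitz and $\lambda=O(n^2)$. Cauchy's inequality gives:
\[ d_v\log\|\Phi\|_v\leq k\lambda\,\big(f(q)-\mu_v(f)+\delta/2\big)+C(k+i\log n+j)\, , \]
and the same bound without the first term at the other places of $S$.

Now fix global sections $\partial_1,\ldots,\partial_l$ that generate $T_W\otimes Q$. From a fixed set of generators of $T_X\otimes P$, choose a section $\partial$ that does not vanish at $q$. The polynomial $\Phi(\partial,u_1\partial_1+\cdots+u_l\partial_l)$ in $u_1,\ldots,u_l$ has a non-zero coefficient $\gamma$, which lies in the fiber of $iP+jQ$ at $z_q$. A coefficient is bounded by the supremum on the unit polydisc. So $\|\gamma\|_w\leq C_w^{i+j}\|\Phi\|_w$, with constants $C_w$ that equal $1$ for almost all $w$. Averaging over the conjugates and summing over $w$, we obtain:
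\[ -i\,h_{\ov P}(q)-j\,h_{\ov Q}(y_q)\leq-k\lambda\delta/2+C(k+i\log n+j)\, . \]
By (\ref{heightbounds}) this implies:
\[ kn^2\delta^2/\beta\leq C(k+iR+jn^2R)\leq Ck+2Cc_1\,kn^2\delta^2/\beta\, . \]
This is a contradiction if $c_1$ is small enough and $C_1$ is large enough.
\end{proof}

\begin{proof}[Proof of Theorem C]
Let $\mathcal N(\delta)$ be the number of $q\in X_n$ with $h(q)\leq R$ and $|\langle f\rangle_q-\mu_v(f)|\geq\delta$. We claim that for $0<\delta\leq\beta$:
\begin{equation} \label{tail}
\mathcal N(\delta)\leq C\beta R\,n^{2-\kappa}/\delta^2\, .
\end{equation}
If $n^2\delta^2/\beta<C_1$, this follows from $\mathcal N(\delta)\leq gn^2$. Otherwise we apply Propositions \ref{section}, \ref{vanishing} and \ref{dysonprop} to $f$ and to $-f$. The $O(n^{2-\kappa})$ points outside $X_n^\circ$ are absorbed, since $\beta/\delta^2\geq 1$. This proves the claim.

The function $\mathcal N$ is non-increasing and vanishes beyond $2\beta$. So (\ref{tail}) holds for all $\delta>0$, with a larger constant. The sum in the theorem equals $\int_0^{2\beta}2\delta\,\mathcal N(\delta)\,d\delta$. The range $\delta\leq\beta/n$ contributes at most $g\beta^2$. By (\ref{tail}) the remaining range contributes $O(\beta R\,n^{2-\kappa}\log n)$.
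\end{proof}

\section{Weierstrass points on an annulus} \label{annulus}

Let $v$ be a place at which $J$ does not have potentially good reduction. We replace $K$ by a finite extension over which $X$ has split semistable reduction at $v$. Let $\varpi\in K$ be a uniformizer at $v$, and normalize the valuation by $\ord\varpi=1$.

The reduction has a non-separating node, and the inverse image of this node in $X_v$ is an open annulus. After a further ramified extension, we may assume that it contains a closed annulus:
\[ \uu=\{0\leq\ord s\leq 1\}\, . \]
By approximation we may take the coordinate $s$, on a neighborhood of $\uu$, to be the restriction of a rational function on $X$. We identify the skeleton of $\uu$ with $[0,1]$ via $x=\ord s$. Since the node is non-separating, Zhang's formula (\cite{zh}, Section 3) shows that on this interval $\mu_v$ is a positive multiple of $dx$.

We use Raynaud's uniformization \cite{bl}, enlarging $K$ at the outset if necessary. It provides an extension $G$ of an abelian scheme $B$ by a split torus $T$ over the valuation ring, and an analytic homomorphism $G^{\mathrm{an}}\to J^{\mathrm{an}}$. This homomorphism is a topological covering, and it identifies the formal groups. The pull-back of $\oo_J(\Theta)$ to $G^{\mathrm{an}}$ is the pull-back of a line bundle on $B$.

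\begin{lem} \label{shape}
There are a point $a_0\in J(K_v)$, an analytic homomorphism $\chi\colon\mathbb G_m^{\mathrm{an}}\to J^{\mathrm{an}}$ induced by a cocharacter of $T$, and an analytic map $\eta$ from $\uu$ to the formal group of $J$, all defined over $K_v$, such that on $\uu$:
\[ \iota(s)=a_0+\chi(s)+\eta(s)\, . \]
\end{lem}
\begin{proof}
On an open annulus containing $\uu$, the map $\iota$ lifts to $G^{\mathrm{an}}$, because the annulus is contractible. The induced map to $B^{\mathrm{an}}$ has image in a single residue class. Indeed, the special fiber of a formal model of a closed annulus is a connected union of rational curves, and such a union maps to a point in an abelian variety.

Over this residue class we trivialize the formal $T$-torsor $G\to B$. The $T$-coordinates of the lift are units on the open annulus. So each has the form $cs^l(1+u(s))$, with $l\in\zz$ and $|u|<1$ everywhere. The exponents $l$ define $\chi$. The remaining factor of the lift takes its values in a single coset of the formal group. We take $a_0=\iota(1)$.
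\end{proof}

\begin{prop} \label{denominators}
There is a finite set $\mathcal F\subset\zz^2\setminus\{0\}$ such that the following holds for all large $n$. If a circle $\{\ord s=x\}$ in $\uu$ meets $X_n$, then it contains $O(n)$ points of $X_n$, and $(in+j)x\in\zz$ for some $(i,j)\in\mathcal F$.
\end{prop}
\begin{proof}
Let $p$ be the residue characteristic. Let $\mathbb D$ be a closed polydisc in the Lie algebra of $J$ which the exponential maps isomorphically onto a subgroup of the formal group. The image of $\eta$ lies in a closed polydisc of radius less than one. So for some $r$ we have $p^r\eta(s)=\exp u(s)$, with $u\colon\uu\to\mathbb D$ analytic.

Write $n=n_0+p^rm$ with $0\leq n_0<p^r$. On the given circle put $w=s^n\varpi^{-\lfloor nx\rfloor}$, so that $0\leq\ord w\leq 1$. By Lemma \ref{shape}:
\[ n\,\iota(s)=a+\chi(w)+n_0\eta(s)+\exp(mu(s))\, ,\qquad a=na_0+\chi(\varpi^{\lfloor nx\rfloor})\in J(K_v)\, . \]
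As $J(K_v)$ is compact, we can write $a=a_1+\exp b$, with $b\in\mathbb D(K_v)$ and $a_1$ in a fixed finite set. We regard $\mathbf t=(b,m)$ as a $K_v$-point of a closed polydisc $\mathbb B$. It then suffices to treat each of the finitely many analytic maps:
\[ \Psi\colon\mathbb B\times\uu\times\uu\to J^{\mathrm{an}}\, ,\qquad\Psi(\mathbf t,w,s)=a_1+\chi(w)+n_0\eta(s)+\exp(b+mu(s))\, . \]

The map $\Psi$ lifts to $G^{\mathrm{an}}$, and the image of the lift in $B^{\mathrm{an}}$ lies in one residue class. So $\Psi^*\oo_J(\Theta)$ is trivial, and the canonical section pulls back to a function:
\[ \sum_{(i,j)\in\zz^2}c_{ij}(\mathbf t)\,w^is^j\, , \]
with coefficients $c_{ij}$ in the Tate algebra of $\mathbb B$ over $K_v$.

The ideal generated by the $c_{ij}$ is closed, and it is generated by those with $(i,j)$ in some finite set $\mathcal F_0$. By the open mapping theorem, each $c_{ij}$ is a combination of these generators with coefficients of norm at most $C\|c_{ij}\|$. The monomials indexed by $\mathcal F_0$ are bounded away from zero on $\uu\times\uu$. So at every point:
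\[ |c_{ij}(\mathbf t)w^is^j|\leq C\,\|c_{ij}w^is^j\|_{\sup}\max_{(i',j')\in\mathcal F_0}|c_{i'j'}(\mathbf t)w^{i'}s^{j'}|\, . \]
The supremum norms tend to zero. Hence there is a finite set $\mathcal F_1\supset\mathcal F_0$ such that, wherever the terms are not all zero, those outside $\mathcal F_1$ are strictly smaller than the largest term.

Now specialize $\mathbf t$ and substitute $w=s^n\varpi^{-\lfloor nx\rfloor}$. We obtain a Laurent series in $s$ over $K_v$ that cuts out $X_n$ on the circle. It is non-zero, since $X_n$ is a divisor. For large $n$ the exponents $in+j$ with $(i,j)\in\mathcal F_1$ are distinct. So no cancellation occurs among the largest terms, and all dominant monomials on the circle have exponents of this form.

The number of zeros on the circle is the difference between the largest and the smallest dominant exponent, so it is $O(n)$. If there is a zero, then two monomials with coefficients in $K_v$ have the same valuation on the circle. The difference of their exponents times $x$ is then an integer. We take for $\mathcal F$ the non-zero differences of elements of $\mathcal F_1$, for all the maps $\Psi$.
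\end{proof}

\section{Proof of Theorems A and B} \label{proofAB}

Enlarging $K$ can only decrease the degree of a point, so we are free to do so. We take $\ov A$ to be the pull-back, under a non-constant map $X\to\pp^1$, of $\oo(1)$ with the canonical metrics of a Latt\`es map. Such a bundle is nef and satisfies $\ov A^2=0$. We put $R=n^{\epsilon/4}$. By Lemma \ref{meanheight} we may discard the points of height greater than $R$.

Both proofs use the following consequence of Theorem C. Let $m\geq 1$, and let $(f_a)$ be a finite family of functions such that every sum $\sum_a\pm f_a$ is a test function bounded by $m^{-2}$. Averaging Theorem C over all choices of signs gives:
\begin{equation} \label{signs}
\sum_{\substack{q\in X_n\\ h(q)\leq R}}\ \sum_a\big(\langle f_a\rangle_q-\mu_v(f_a)\big)^2\leq Cm^{-2}R\,n^{2-\kappa}\log n\, .
\end{equation}

\begin{proof}[Proof of Theorem A]
We may assume that $\epsilon<\kappa/2$ and that $K$ has a complex place $v$. Outside a finite set, $c_1(\ov A)_v$ is a smooth positive form. Choose a closed coordinate square in $X_v$ that avoids this set, and identify it with $[0,1]^2$. Let $\phi\geq 0$ be a non-zero smooth function with compact support in $(0,1)^2$. Put:
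\[ f_a(z)=m^{-2}\phi(mz-a)\, ,\qquad a\in\{0,\ldots,m-1\}^2\, . \]
These functions have disjoint supports, and their derivatives up to order two are bounded independently of $m$. After multiplying $\phi$ by a small constant, (\ref{signs}) applies. We have $\mu_v(f_a)\geq cm^{-4}$.

If $[K(q)\colon K]\leq m^2/2$, then $\langle f_a\rangle_q=0$ for at least $m^2/2$ indices $a$. So $q$ contributes at least $cm^{-6}$ to (\ref{signs}). The number of such points with $h(q)\leq R$ is therefore $O(m^4R\,n^{2-\kappa}\log n)$. We conclude by taking $m=\lceil 2n^{\kappa/4-\epsilon/2}\rceil$.
\end{proof}

\begin{proof}[Proof of Theorem B]
Let $v$, $\uu$ and $s$ be as in Section \ref{annulus}, and fix an embedding $\ov K\subset\ov K_v$. Take the Latt\`es map induced by doubling on $y^2=z(z-1)(z-\varpi^{2r})$. For large $r$, its canonical measure at $v$ is uniform on a segment that contains the segment $r\leq\ord z\leq r+1$ (see \cite{dky}, Section 3). We define $\ov A$ using the map $z=\varpi^rs$. On the skeleton of $\uu$, the measure $c_1(\ov A)_v$ then dominates a positive multiple of $dx$.

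Put:
\[ m=\lfloor n^{\kappa/3-\epsilon/4}\rfloor\, ,\qquad E=n^{1-\epsilon/2}\, . \]
Let $0\leq\phi\leq 1$ be a non-zero smooth function with compact support in $(0,1)$. For $0\leq a<m$ define $f_a=m^{-2}\phi(m\ord s-a)$ on $\uu$, and $f_a=0$ elsewhere. The Laplacian of $f_a$ is a fixed multiple of $\phi''(mx-a)\,dx$. All the $f_a$ are constant on discs of one fixed small radius. So after multiplying $\phi$ by a small constant, (\ref{signs}) applies. We have $\mu_v(f_a)=c_2m^{-3}$ for a constant $c_2>0$.

Call a point $q\in X_n\cap\uu$ \emph{special} if the rational number $\ord s(q)$ has denominator less than $E$. By Proposition \ref{denominators}, this denominator divides one of boundedly many non-zero integers of size $O(n)$. These integers have $O(n^{\epsilon/4})$ divisors. So special points lie on $O(En^{\epsilon/4})$ circles, each of which contains $O(n)$ points of $X_n$. Thus there are $O(n^{2-\epsilon/4})$ special points. We discard all Galois orbits in which the proportion of special points exceeds $c_2/8$. Together they contain $O(n^{2-\epsilon/4})$ points.

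Let $O$ be a remaining Galois orbit, and suppose that $\#O\leq mE/4$. Consider the $m$ open annuli $a/m<\ord s<(a+1)/m$ in $\uu$. A non-special point in one of them has at least $E$ conjugates over $K_v$, because the denominator of $\ord s$ divides its ramification index. These conjugates all lie in $O$ and in the same annulus. Hence at most $m/4$ of the annuli contain a non-special point of $O$. Also, at most $m/4$ of them contain more than $c_2\,\#O/(2m)$ special points of $O$. For the other indices $a$, of which there are at least $m/2$, and for $q\in O$ we have:
\[ \langle f_a\rangle_q\leq\frac{c_2}{2m}\cdot m^{-2}=\frac12\,\mu_v(f_a)\, . \]
So each $q\in O$ contributes at least $c_2^2m^{-5}/8$ to (\ref{signs}).

The total number of points in such orbits is therefore:
\[ O(m^3R\,n^{2-\kappa}\log n)=O(n^{2-\epsilon/2}\log n)\, . \]
Every other remaining point has degree greater than $mE/4$. For large $n$ this exceeds $n^{1+\kappa/3-\epsilon}$, which proves the theorem.
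\end{proof}

\end{document}
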